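# Second-Order Stability of Brenier Potentials and Limit Theorems for Arbitrary Targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Brenier potential of a compactly supported log-concave source is known to be a Lipschitz function of the target measure for the Wasserstein distance. We prove a Lipschitz bound in which Lipschitz test functions are replaced by differences of convex functions. It holds for arbitrary compactly supported targets, with a dimension-free constant. As a consequence, the empirical Brenier potential of every such target converges at the minimax rate $n^{-2/d}$ when $d\ge5$, the square of the rate given by Wasserstein stability. When $d\le 3$ and the source density is bounded below, it satisfies a central limit theorem in $L^2$, again for every target. The proofs rest on a second-order estimate for the linearized Monge–Ampère equation which requires no ellipticity.

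## 1. Introduction

Solutions of elliptic equations are expected to be two derivatives smoother than their data. For the Monge–Ampère equation of optimal transport, this gain underlies the fast rates and limit laws of statistical optimal transport. It has been available when the transport map is regular, a property which may fail as soon as the support of the target is not convex. In this paper we obtain such a gain without any regularity of the map or of the target.

Let $\rho$ be a log-concave probability measure on $\mathbb R^d$, that is, one with density $e^{-V}$ for a convex function $V:\mathbb R^d\to\mathbb R\cup\{+\infty\}$. Let $K$ be its support. For a compactly supported probability measure $\mu$, Brenier's theorem provides a convex function $\phi_\mu$ whose gradient $T_\mu=\nabla\phi_\mu$ pushes $\rho$ onto $\mu$. The normalization $\int\phi_\mu\,d\rho=0$ makes it unique on $K$. When $K$ is compact we also consider the dual potential
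$$\psi_\mu(y)=\max_{x\in K}\{\langle x,y\rangle-\phi_\mu(x)\}.$$

Letrouit and Manole [15, Theorem 1.4] proved that if $K$ lies in a ball of radius $R$, then
$$\|\phi_\mu-\phi_\nu\|_{L^2(\rho)}\le 2R\,W_2(\mu,\nu).\tag{1.1}$$
For uniform sources, such a bound also appears in [19]. Since $W_2$ behaves like a Sobolev norm of order $-1$, this is a gain of one derivative. It is observed in [15, Section 2] that linearization predicts a gain of two, but that the known proofs of this give constants which depend on the smoothness of the targets.

A uniform second-order bound has to be formulated with care. The potentials of $\delta_0$ and $\frac12(\delta_{\varepsilon e_1}+\delta_{-\varepsilon e_1})$ differ by order $\varepsilon$, whereas test functions with bounded Hessian only detect a difference of order $\varepsilon^2$. Test functions must therefore be allowed to have corners.

Let $\mathcal F$ be the set of convex $1$-Lipschitz functions on $\mathbb R^d$, and let $\mathcal D=\mathcal F-\mathcal F$. For $1\le p<\infty$, we define the *convex discrepancy*
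$$Z_p(\mu,\nu)=\sup_{h\in\mathcal D}\ \frac{\left|\int h\,d(\mu-\nu)\right|}{\big((\mu+\nu)\{h\ne0\}\big)^{1-1/p}},\tag{1.2}$$
with the convention $0/0=0$. Hölder's inequality along an optimal coupling gives
$$Z_p(\mu,\nu)\le 2W_p(\mu,\nu).\tag{1.3}$$
This bound only uses that the elements of $\mathcal D$ are $2$-Lipschitz. Their Hessians are also measures, and $Z_p$ can be far smaller than $W_p$. For example, between the uniform measure on a cube and its empirical measure, $W_p$ is at least of order $n^{-1/d}$, while $Z_p$ is at most of order $n^{-2/d}$ when $2\le p<d/2$.

### 1.1. Main Results

**Theorem 1.1.** *Let $\rho$ be a log-concave probability measure supported in a ball of radius $R$, and let $2\le q<p<\infty$. For all compactly supported probability measures $\mu,\nu$,*
$$\|\phi_\mu-\phi_\nu\|_{L^q(\rho)}+\|\psi_\mu-\psi_\nu\|_{L^q(\mu+\nu)}\le C_q\Big(\frac1q-\frac1p\Big)^{-q}R\,Z_p(\mu,\nu),$$
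*where $C_q$ depends only on $q$.*

The inequality is false for $p<q$ when $d\ge2$, as the example of [19] shows. On the cube $[-1,1]^d$, the potentials $\max(|x_1|,a)$ and $\max(|x_1|,a+ax_2/2)$ are at $L^q$ distance of order $a^{1+1/q}$ modulo constants, while their targets satisfy $W_p\le a^{1+1/p}$. We do not treat the case $p=q$, so Theorem 1.1 does not formally contain (1.1).

Convex test functions are natural here, because the potentials control them in return. If $\rho$ is uniform on $K$, then
$$Z_1(\mu,\nu)\le 4\,\frac{|\partial K|}{|K|}\,\|\phi_\mu-\phi_\nu\|_{L^\infty(K)};\tag{1.4}$$
see Appendix A.3.

At the price of a logarithm, the theorem extends to all log-concave sources. This includes Gaussians, as well as the sources of [15, Corollary 1.3] for which Lipschitz stability in $W_2$ fails. Let $B$ denote the closed unit ball.

**Corollary 1.2.** *Let $\rho$ be any log-concave probability measure, and let $2\le q<p<\infty$. For $\mu,\nu\in\mathcal P(B)$ and $Z=Z_p(\mu,\nu)$,*
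$$\|\phi_\mu-\phi_\nu\|_{L^q(\rho)}\le C(\rho,q)\,p\,\Big(\frac1q-\frac1p\Big)^{-q}Z\log\Big(2+\frac1Z\Big).$$

### 1.2. Consequences for Statistical Optimal Transport

Let $Y_1,\dots,Y_n$ be independent with law $\mu$, and let $\hat\mu_n$ be their empirical measure. We say that a compact set $S\subset B$ has *dimension at most $m$*, for an integer $m\ge1$, if it is covered by finitely many images of $[0,1]^m$ under $C^2$ maps. The choice $S=B$, $m=d$ is always allowed, and imposes nothing on $\mu$ beyond bounded support.

**Theorem 1.3.** *Let $\rho$ be log-concave with compact support, and let $S\subset B$ have dimension at most $m$. There is $C=C(\rho,S,m)$ such that, for all $\mu\in\mathcal P(S)$ and $n\ge2$,*
$$\Big(\mathbb E\|\phi_{\hat\mu_n}-\phi_\mu\|_{L^2(\rho)}^2\Big)^{1/2}\le C\begin{cases}n^{-2/m},&m\ge5,\\ n^{-1/2}\log^3n,&m\le4.\end{cases}\tag{1.5}$$
*The same bound holds for $\psi_{\hat\mu_n}-\psi_\mu$ in $L^2(\mu)$. For a log-concave source with unbounded support, (1.5) holds with one more factor $\log n$.*

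*Conversely, for every log-concave $\rho$ there is $c>0$ such that every estimator $\hat\phi$ based on $Y_1,\dots,Y_n$ satisfies*
$$\sup_{\mu\in\mathcal P(B)}\Big(\mathbb E\|\hat\phi-\phi_\mu\|_{L^2(\rho)}^2\Big)^{1/2}\ge c\max\{n^{-2/d},n^{-1/2}\}.\tag{1.6}$$

Below dimension four, the empirical potential is an average of independent terms up to a uniformly negligible error.

**Theorem 1.4.** *Let $\rho$ be log-concave, with density bounded away from zero on its compact support. Let $S\subset B$ have dimension at most $3$. There are $\eta=\eta(d)>0$ and $C=C(\rho,S)$ with the following property. Each $\mu\in\mathcal P(S)$ admits a centered function $I_\mu\in L^2(\mu;L^2(\rho))$, of norm at most $C$, such that for all $n\ge1$,*
$$\mathbb E\Big\|\phi_{\hat\mu_n}-\phi_\mu-\frac1n\sum_{i=1}^nI_\mu(Y_i)\Big\|^2_{L^2(\rho)}\le Cn^{-1-2\eta}.\tag{1.7}$$
*In particular, $\sqrt n(\phi_{\hat\mu_n}-\phi_\mu)$ converges in law in $L^2(\rho)$ to the centered Gaussian element with the covariance of $I_\mu(Y_1)$.*

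*If the $n$-th sample is instead drawn from $\mu^{(n)}\in\mathcal P(S)$, where $\mu^{(n)}\to\mu$ weakly, then $\sqrt n(\phi_{\hat\mu_n}-\phi_{\mu^{(n)}})$ has the same limit.*

The last assertion implies that Efron's bootstrap is almost surely consistent. For a uniform source on a convex body, the two theorems show that the plain semi-discrete potential is minimax optimal over all targets in $B$ whenever $d\ne4$, and optimal up to logarithms when $d=4$.

### 1.3. Connections to Earlier Work

The existing literature divides according to whether the target is assumed to be regular.

For regular transport problems, linearization gives precise results. Manole, Balakrishnan, Niles-Weed and Wasserman [17] used it to prove limit laws for smoothed estimators of the map. The work closest to Theorems 1.3 and 1.4 is that of González-Sanz, Mordant and Sheng [9], who obtained fast rates and a functional central limit theorem for the empirical potential when the population potential is smooth and strongly convex. Limit laws are also known for a fixed target with finitely many atoms [6, 22]. These arguments use a nondegeneracy of the linearized operator which depends on the target.

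For arbitrary targets, Delalande and Mérigot [7] and Letrouit and Mérigot [16] bound the variance of the difference of potentials by $\int(\psi_\mu-\psi_\nu)\,d(\nu-\mu)$. This involves only convex test functions and covers sources that are not log-concave, but it yields the square root $Z_1^{1/2}$. Linear bounds in $W_2$ are proved in [19, 15, 21]. Han and Zhu [12] characterize the sources for which they hold, and show that they can fail for nonconvex supports and rough densities. For $d\ge5$, both types of bound give the rate $n^{-1/d}$; see [8] for the Wasserstein rates. The faster rate $n^{-2/d}$ was known for the transport *cost* [5, 18], as was its adaptation to the dimension of the support [13]. Our use of the entropy of convex functions follows those papers.

Several tools in our proof are borrowed. From [15] we take the dual Neumann problem, and the observation that the Jacobian of its flux has real eigenvalues. We replace the Bochner formula used there by a contact set argument, modelled on Cabré's proof of the isoperimetric inequality [3]. Estimating second derivatives through contact sets is classical [4], and was done for the linearized Monge–Ampère equation in [11] when the determinant is bounded above and below. Unbounded data are treated by partial balayage [10]. The idea of using it in place of a Calderón–Zygmund decomposition comes from the work [20] on Riesz transforms.

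### 1.4. Outline

Section 2 explains the argument informally. Section 3 reduces stability to a statement about the linearized equation. Section 4 proves that statement for smooth data, and deduces Theorem 1.1 and Corollary 1.2. Section 5 contains the statistical results. The passage to nonsmooth data and the proofs of (1.4) and (1.6) are in Appendix A.

### 1.5. Notation

We write $\mathcal P(S)$ for the probability measures on $S$, and $\|h\|_S=\sup_S|h|$. The subdifferential of $\chi$ is $\partial\chi$, and $\operatorname{div}_\rho g=\operatorname{div}g-\langle\nabla V,g\rangle$. Each $\phi_\mu$ is extended to a convex Lipschitz function on $\mathbb R^d$. For $s\ge0$, the soft thresholding function is
$$\Phi_s(a)=(a-s)_+-(-a-s)_+ .$$

The class $\mathcal F$ is convex, and is closed under maxima, addition of constants and finite pointwise limits. Hence, if $h=\chi-\chi'\in\mathcal D$, then $-h$, $h+c$ and $h_+=\max(\chi,\chi')-\chi'$ belong to $\mathcal D$.

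For measures on $S\subset B$, it suffices in (1.2) to consider functions with $\|h\|_S\le4$. Indeed, a function in $\mathcal D$ with a zero on $S$ satisfies this bound. If $h$ has no zero on $S$, subtracting one of its values on $S$ does not decrease the quotient.

## 2. Proof strategy

This section is heuristic and is not used in the proofs. Take $q=2$, suppose that all data are smooth, and write $\phi,\psi,T$ for the objects attached to $\mu$.

To test $u=\phi_\nu-\phi$ against a centered function $f$, solve the linearized Monge–Ampère equation
$$\operatorname{div}_\rho(\nabla v\circ T)=f$$
with no flux through $\partial K$. Integration by parts gives
$$-\int fu\,d\rho=\int v\,d(\nu-\mu)-\int\big[v(T_\nu)-v(T)-\langle\nabla v(T),T_\nu-T\rangle\big]\,d\rho.\tag{2.1}$$
The estimate of [15] bounds $\nabla v$ in $L^2(\mu)$. To exploit (2.1) we need second-order information on $v$, and the only available unit of comparison is $\psi$ itself. We prove that if $\|f\|_{L^2(\rho)}\le1$, then for every $\lambda>0$ there is $\chi\in\mathcal F$ such that
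$$v=\lambda(\chi-\psi)\quad\text{outside a set of $\mu$-measure }5\lambda^{-2}.\tag{2.2}$$

This controls both terms of (2.1). First, taking $\lambda=2^k$ decomposes $v$ into elements of $2^{k+1}\mathcal D$ supported on sets of measure $O(4^{-k})$. Their contributions to the linear term sum to $O(Z_p)$ when $p>2$.

Second, the convexity of $\chi$ bounds the Taylor remainder of $v$ from below by $-\lambda$ times that of $\psi$. A truncation argument shows that the latter has size $(Z_p\|u\|)^{1/2}+Z_p$. We obtain $\|u\|\lesssim Z_p+(Z_p\|u\|)^{1/2}$, and hence $\|u\|\lesssim Z_p$.

The exceptional set in (2.2) must also be small for $\nu$, so we actually linearize at a mixture of the two targets. This has another benefit. When the two expansions are averaged, their linear terms cancel, so that the potential of a mixture is very close to the mixture of the potentials. Applied to two parts of a sample, this gives the central limit theorem.

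## 3. Reduction to a linear estimate

In this section $\rho$ is log-concave with support $K\subset B$. The rigorous form of (2.2) is the following proposition, proved in Section 4 and Appendix A.1. The random vector $G$ plays the role of $\nabla v(T(X))$, which need not be defined for a singular target.

**Proposition 3.1.** *Let $\mu$ be compactly supported, and write $\psi=\psi_\mu$, $T=T_\mu$. Let $1<r\le2$, and let $f\in C^\infty(\mathbb R^d)$ satisfy $\int f\,d\rho=0$ and $\|f\|_{L^r(\rho)}\le1$. There exist a random pair $(X,G)$, with $X\sim\rho$ and $\mathbb E|G|<\infty$, and functions $\chi_k\in\mathcal F$, $k\ge4$, such that, with $v_k=2^k(\chi_k-\psi)$:*

*(a) $\mathbb E\langle G,\nabla u(X)\rangle=-\int fu\,d\rho$ for every Lipschitz function $u$;*

*(b) $\mu\{v_{k+1}\ne v_k\}\le12\cdot2^{-rk}$;*

*(c) $\mathbb P\{X+2^{-k}G\notin\partial\chi_k(T(X))\}\le6\cdot2^{-rk}$.*

Fix $2\le q<p<\infty$, and set
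$$r=\frac q{q-1},\qquad\gamma=\frac1q-\frac1p .$$
Constants $C$ in this section depend only on $q$. Let $\mu_0,\mu_1$ be compactly supported, let $t\in[\frac13,\frac23]$, and set
$$\mu=(1-t)\mu_0+t\mu_1,\qquad Z=Z_p(\mu_0,\mu_1).$$
We write $\phi,\psi,T$ for the objects attached to $\mu$, and $\phi_i,\psi_i,T_i$ for those attached to $\mu_i$. Put
$$u_i=\phi_i-\phi,\qquad w_i=\psi-\psi_i,\qquad M=\max_{i=0,1}\|u_i\|_K .$$
Then $w_i\in\mathcal D$ and $|w_i|\le M$ on $\mathbb R^d$.

Since $\mu_0+\mu_1\le3\mu$, and $\mu_i-\mu$ is a multiple of $\mu_0-\mu_1$ by a factor of modulus at most one,
$$\Big|\int h\,d(\mu_i-\mu)\Big|\le3Z\,\mu\{h\ne0\}^{1-1/p}\qquad\text{for all }h\in\mathcal D.\tag{3.1}$$
Let $Z_*\le Z$ be the supremum defining $Z_p(\mu_0,\mu_1)$, restricted to functions with $|h|\le M$. For such functions, (3.1) holds with $Z_*$ in place of $Z$.

For $\rho$-almost every $x$, the definition of the dual potentials gives
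$$w_i(Tx)\le u_i(x),\qquad w_i(T_ix)=u_i(x)+D_i(x),$$
where
$$D_i(x)=\psi(T_ix)-\psi(Tx)-\langle x,T_ix-Tx\rangle\ge0 .$$
Consequently $\Delta_i=w_i\circ T_i-w_i\circ T$ satisfies
$$0\le D_i\le\Delta_i,\qquad|w_i\circ T-u_i|\le\Delta_i.\tag{3.2}$$
We measure $\Delta_i$ by the Lorentz norm
$$N_i=\int_0^\infty\rho\{\Delta_i>s\}^{1/q}\,ds .$$
Minkowski's inequality gives $\|\Delta_i\|_{L^q(\rho)}\le N_i$, and so
$$\|w_i\|_{L^q(\mu)}\le\|u_i\|_{L^q(\rho)}+N_i.\tag{3.3}$$

### 3.1. Linearization at the mixture

**Lemma 3.2.** *For every $f$ as in Proposition 3.1 there is $v\in L^1(\mu)$ such that, for both $i=0$ and $i=1$,*
$$-\int fu_i\,d\rho\le\int v\,d(\mu_i-\mu)+CN_i,\qquad\Big|\int v\,d(\mu_i-\mu)\Big|\le\frac{CZ}\gamma .$$

*Proof.* We have $v_{k+1}-v_k=2^{k+1}h_k$, where
$$h_k=\chi_{k+1}-\tfrac12(\chi_k+\psi)\in\mathcal D .$$
By (b), $h_k$ vanishes somewhere on the support of $\mu$, since $12\cdot 2^{-4}<1$. It is therefore bounded on this support uniformly in $k$. As $r>1$, property (b) then shows that $v_k$ converges in $L^1(\mu)$ and $\mu$-almost everywhere to a function $v$, with
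$$\mu\{v\ne v_k\}\le24\cdot2^{-rk}.$$
Apply (3.1) to $\chi_4-\psi$ and to each $h_k$. Since $1-r(1-1/p)=-r\gamma$,
$$\Big|\int v\,d(\mu_i-\mu)\Big|\le48Z+72Z\sum_{k\ge4}2^{-r\gamma k}\le\frac{CZ}\gamma .$$

For the first inequality, set $Y=T(X)$ and $Y'=T_i(X)$. Their laws are $\mu$ and $\mu_i\le3\mu$. Let $\kappa$ be the least $k\ge4$ for which
$$v_k(Y)=v(Y),\qquad v_k(Y')=v(Y'),\qquad X+2^{-k}G\in\partial\chi_k(Y).$$
Then $\mathbb P(\kappa>k)\le(24+72+6)2^{-rk}$. Hence $\kappa$ is almost surely finite, and every event $A$ satisfies
$$\mathbb E[2^\kappa\mathbf 1_A]\le\int_0^\infty\min\{Cs^{-r},\mathbb P(A)\}\,ds\le C\,\mathbb P(A)^{1/q}.$$
Taking $A=\{\Delta_i(X)>s\}$ and integrating in $s$, we get $\mathbb E[2^\kappa\Delta_i(X)]\le CN_i$.

The subgradient inequality for $\chi_\kappa$ gives
$$\begin{aligned}v(Y')-v(Y)&=2^\kappa\big[\chi_\kappa(Y')-\chi_\kappa(Y)-\psi(Y')+\psi(Y)\big]\\&\ge\langle G,Y'-Y\rangle-2^\kappa D_i(X).\end{aligned}$$
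Since $Y'-Y=\nabla u_i(X)$, we conclude by taking expectations and using (a) and (3.2). ∎

### 3.2. The remainder

**Lemma 3.3.** *We have $N_i\le C\gamma^{-1}Z_*^{1/q}\,\|w_i\|_{L^q(\mu)}^{1-1/q}$.*

*Proof.* Let $\delta=\|w_i\|_{L^q(\mu)}$ and $s>0$. Whenever $b\ge a$, we have $\Phi_s(b)-\Phi_s(a)\ge(b-a-2s)_+$. Since $\Delta_i\ge0$, it follows that
$$s\,\rho\{\Delta_i>3s\}\le\int\big[\Phi_s(w_i\circ T_i)-\Phi_s(w_i\circ T)\big]\,d\rho=\int\Phi_s(w_i)\,d(\mu_i-\mu).$$
The functions $(w_i-s)_+$ and $(-w_i-s)_+$ belong to $\mathcal D$, are bounded by $M$, and vanish where $|w_i|\le s$. By (3.1) and Markov's inequality,
$$\rho\{\Delta_i>3s\}\le\frac{6Z_*}s\min\Big\{1,\frac\delta s\Big\}^{q(1-1/p)}.$$
If $\delta=0$, this gives $N_i=0$. Otherwise,
$$N_i\le3(6Z_*)^{1/q}\Big(\int_0^\delta s^{-1/q}\,ds+\delta^{1-1/p}\int_\delta^\infty s^{-1-\gamma}\,ds\Big)\le\frac C\gamma Z_*^{1/q}\delta^{1-1/q}.\qquad∎$$

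### 3.3. A general stability estimate

**Theorem 3.4.** *In the setting of this section,*
$$\|u_i\|_{L^q(\rho)}+\|w_i\|_{L^q(\mu)}\le C\gamma^{-q}Z\qquad(i=0,1),\tag{3.4}$$
$$\|(1-t)\phi_0+t\phi_1-\phi\|_{L^q(\rho)}\le C\gamma^{-q}Z_*^{1/q}Z^{1-1/q}.\tag{3.5}$$

*Proof.* By duality and density, every centered $u\in L^q(\rho)$ satisfies $\|u\|_{L^q(\rho)}\le2\sup_f(-\int fu\,d\rho)$, where $f$ ranges over the functions allowed in Proposition 3.1. Lemma 3.2 therefore gives
$$\|u_i\|_{L^q(\rho)}\le C\gamma^{-1}Z+CN_i.\tag{3.6}$$
By (3.3) and Lemma 3.3, the finite number $\delta=\|w_i\|_{L^q(\mu)}$ satisfies
$$\delta\le C\gamma^{-1}Z+C\gamma^{-1}Z^{1/q}\delta^{1-1/q}.$$
Hence $\delta\le C\gamma^{-q}Z$. Using Lemma 3.3 again,
$$N_i\le C\gamma^{-q}Z_*^{1/q}Z^{1-1/q}.\tag{3.7}$$
Together with (3.6), this proves (3.4).

Next, average the first inequality of Lemma 3.2 over $i=0,1$ with weights $1-t$ and $t$. The terms containing $v$ cancel. By duality, the left side of (3.5) is at most $C(N_0+N_1)$, and (3.7) concludes the proof. ∎

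## 4. Proof of Theorem 1.1 and Corollary 1.2

It remains to prove Proposition 3.1. In Sections 4.1 and 4.2 we make the following assumptions:

- $K\subset B$ is a convex body with smooth boundary and outer normal $n_K$;
- $V$ is smooth and convex on $K$;
- $\phi\in C^\infty(\mathbb R^d)$ has positive definite Hessian.

We set $T=\nabla\phi$ and $\psi(y)=\max_{x\in K}\{\langle x,y\rangle-\phi(x)\}$. For a function $U$ on $K$, let
$$g_U=(\nabla^2\phi)^{-1}\nabla U,\qquad\mathcal LU=\operatorname{div}_\rho g_U .$$
Thus $-\mathcal L$ is the operator $E_\mu$ of [15]. We consider the problem
$$\mathcal LU=f\ \text{ in }K,\qquad\langle g_U,n_K\rangle=0\ \text{ on }\partial K.\tag{4.1}$$

We use the following classical facts [1]. If $2\le s<\infty$ and $f\in L^s(K)$ satisfies $\int f\,d\rho=0$, then (4.1) has a weak solution in $H^1(K)$, unique up to a constant. The centered solution belongs to $W^{2,s}(K)$ and depends continuously on $f\in L^s(K)$. It is smooth up to the boundary when $f$ is. In particular, $U\in C^1(K)$ when $f$ is bounded. These facts are only used qualitatively.

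### 4.1. The contact set

For $U\in C^1(K)$ and $\xi\in K$, define
$$\Theta_\xi(x)=\psi(Tx)+U(x)-\langle\xi,Tx\rangle,\qquad x\in K.$$
The *contact set* $\Gamma(U)$ consists of the points $x\in K$ such that $\xi=x+g_U(x)$ belongs to $K$ and $x$ minimizes $\Theta_\xi$ over $K$. It is compact.

**Lemma 4.1.** *Let $1<r\le2$. Let $U$ solve (4.1), where $f$ is bounded, centered, and satisfies $f\le1$. Then $\Gamma(U)$ is nonempty, and*
$$\rho(K\setminus\Gamma(U))\le4\int|f|^r\,d\rho .$$

*Proof.* Write $g=g_U$ and $\Gamma=\Gamma(U)$. Since $\psi(Tx)=\langle x,Tx\rangle-\phi(x)$ on $K$,
$$\nabla\Theta_\xi(x)=\nabla^2\phi(x)\,(x+g(x)-\xi).\tag{4.2}$$
Let $\xi\in\operatorname{int}K$, and let $x$ minimize $\Theta_\xi$. If $x\in\partial K$, then $\nabla\Theta_\xi(x)=-a\,n_K$ for some $a\ge0$. By (4.2) and the boundary condition,
$$\langle x-\xi,n_K\rangle=-a\langle(\nabla^2\phi)^{-1}n_K,n_K\rangle\le0 .$$
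This is impossible, because $K$ is convex and $\xi$ is an interior point. Hence $x$ is interior and $x+g(x)=\xi$. We have shown that
$$\operatorname{int}K\subset(\mathrm{id}+g)(\Gamma\cap\operatorname{int}K).\tag{4.3}$$

Suppose first that $f$ is smooth. Let $x\in\Gamma\cap\operatorname{int}K$ and $\xi=x+g(x)$. Differentiating (4.2) shows that
$$\nabla^2\phi(x)\,(I_d+\nabla g(x))=\nabla^2\Theta_\xi(x),$$
which is symmetric and positive semidefinite. The eigenvalues of $I_d+\nabla g(x)$ are therefore real and nonnegative. The inequality $a\le e^{a-1}$ and the convexity of $V$ give, at $x$,
$$0\le\det(I_d+\nabla g)\le e^{\operatorname{div}g},\qquad e^{-V(x+g)}\le e^{-V(x)-\langle\nabla V,g\rangle}.$$
By (4.3) and the area formula,
$$1\le\int_{\Gamma\cap\operatorname{int}K}e^{-V(x+g)}\det(I_d+\nabla g)\,dx\le\int_\Gamma e^f\,d\rho .$$
Since $f$ is centered, and $e^a-1-a\le|a|^r$ for $a\le1$, we deduce
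$$\int_{K\setminus\Gamma}e^f\,d\rho\le\int(e^f-1-f)\,d\rho\le\int|f|^r\,d\rho .$$
It follows that
$$\rho(K\setminus\Gamma)\le\rho\{f<-1\}+e\int|f|^r\,d\rho\le4\int|f|^r\,d\rho .$$

For general $f$, fix $s>d+1$. Choose smooth centered functions $f_j\le1$ converging to $f$ in $L^s$. They are obtained by mollifying $f$, subtracting the mean $c_j$, and dividing by $1+|c_j|$. The corresponding solutions $U_j$, normalized to have the same mean as $U$, converge to $U$ in $C^1(K)$. A point lying in infinitely many of the sets $\Gamma(U_j)$ lies in $\Gamma$. The estimate thus passes to the limit by Fatou's lemma. ∎

### 4.2. Removing the upper bound on the data

**Lemma 4.2.** *Let $1<r\le2$, and let $f$ be smooth and centered. There is a nonnegative $z\in C^1(K)$, solving (4.1) with a bounded right-hand side, such that $\tilde f=f+\mathcal Lz$ satisfies*
$$\tilde f\le1,\qquad\int|\tilde f|^r\,d\rho\le\int|f|^r\,d\rho,\qquad\rho\{z>0\}\le\int|f|^r\,d\rho .$$

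*Proof.* If $f\le1$, take $z=0$. Otherwise $b=\int(f-1)_+\,d\rho$ is positive, and $\int(1-f)_+\,d\rho=1+b$. Consider the continuous convex functional on $H^1(K)$ given by
$$J(z)=\int\Big[\tfrac12\langle g_z,\nabla z\rangle+(1-f)_+z_+-(f-1)_+z\Big]\,d\rho .$$
On constants, $J(c)\ge\min(1,b)|c|$. By the Poincaré inequality, $J$ is therefore coercive. Since $J(z_+)\le J(z)$, it has a nonnegative minimizer $z$.

The optimality condition provides a measurable function $\beta:K\to[0,1]$, equal to $1$ on $\Omega=\{z>0\}$, such that $z$ is a weak solution of (4.1) with right-hand side $\beta(1-f)_+-(f-1)_+$. Hence $z\in W^{2,s}(K)$ for every finite $s$, and
$$\tilde f=\min(f,1)+\beta(1-f)_+\le1,$$
with equality on $\Omega$. The first and second derivatives of $z$ vanish almost everywhere on $\{z=0\}$, so $\tilde f=f$ almost everywhere outside $\Omega$.

Both $f$ and $\tilde f$ are centered, which forces $\rho(\Omega)=\int_\Omega f\,d\rho$. Hölder's inequality then gives $\rho(\Omega)\le\int_\Omega|f|^r\,d\rho$. This implies the two remaining bounds. ∎

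**Lemma 4.3.** *Let $1<r\le2$, let $f$ be smooth and centered, and let $U$ solve (4.1). For every $\lambda>0$ there is $\chi\in\mathcal F$ such that*
$$U(x)=\lambda(\chi-\psi)(Tx)\qquad\text{and}\qquad x+\lambda^{-1}g_U(x)\in\partial\chi(Tx)\tag{4.4}$$
*for all $x$ outside a set of $\rho$-measure at most $5\lambda^{-r}\int|f|^r\,d\rho$.*

*Proof.* After dividing $f$ and $U$ by $\lambda$, we may assume $\lambda=1$. Take $z$ from Lemma 4.2, and set $\tilde U=U+z$ and $\Gamma=\Gamma(\tilde U)$. Define
$$\chi(y)=\max_{x\in\Gamma}\big\{\psi(Tx)+\tilde U(x)+\langle x+g_{\tilde U}(x),y-Tx\rangle\big\}.$$
All the slopes belong to $K\subset B$, so $\chi\in\mathcal F$.

By the definition of $\Gamma$, for every $x'\in K$, each of these affine functions is at most $\psi(Tx')+\tilde U(x')$ at the point $y=Tx'$. When $x'\in\Gamma$, the one indexed by $x'$ attains this value. Hence (4.4) holds for $\tilde U$ on $\Gamma$.

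At an interior point where $z=0$ we also have $\nabla z=0$, so $\tilde U=U$ and $g_{\tilde U}=g_U$ there. Thus (4.4) holds for $U$ on $\Gamma\cap\{z=0\}\cap\operatorname{int}K$. Lemmas 4.1 and 4.2 bound the measure of the complement. ∎

The bound of Lemma 4.3 does not depend on $K$, $V$ or $\phi$. Proposition 3.1 follows from it by a compactness argument, given in Appendix A.1.

### 4.3. Conclusion

*Proof of Theorem 1.1.* Translating the source changes neither side of the inequality. Dilating it by a factor $R$ multiplies the left side by $R$. We may thus assume $K\subset B$. Apply (3.4) to the two given measures with $t=\frac12$, and use $\phi_0-\phi_1=u_0-u_1$ and $\psi_1-\psi_0=w_0-w_1$. ∎

*Proof of Corollary 1.2.* For large $R$, let $\rho_R$ be $\rho$ conditioned on $RB$, and let $\tau=1-\rho(RB)$. Set $\mu^R=(T_\mu)_\#\rho_R$ and $\nu^R=(T_\nu)_\#\rho_R$. These measures differ from $\mu$ and $\nu$ by at most $\tau$ on every Borel set. Their Brenier potentials from the log-concave source $\rho_R$ are $\phi_\mu$ and $\phi_\nu$, up to constants.

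Let $h\in\mathcal D$ satisfy $\|h\|_B\le4$, and put $\alpha=(\mu^R+\nu^R)\{h\ne0\}$. If $\alpha\le\tau$, then $|\int h\,d(\mu^R-\nu^R)|\le4\alpha$. If $\alpha>\tau$, this integral is at most $Z(3\alpha)^{1-1/p}+16\tau$. Combining the two cases,
$$Z_p(\mu^R,\nu^R)\le3Z+16\tau^{1/p}.$$

The function $u=\phi_\mu-\phi_\nu$ is $2$-Lipschitz on $K$. If $c_R$ denotes its $\rho_R$-mean, then $|u(x)-c_R|\le4|x|$ on $K\setminus RB$. Theorem 1.1 now gives
$$\|u\|_{L^q(\rho)}\le2\|u-c_R\|_{L^q(\rho)}\le C\gamma^{-q}R\,(Z+\tau^{1/p})+8\big\||x|\mathbf 1_{|x|>R}\big\|_{L^q(\rho)},$$
where $\gamma=1/q-1/p$. A log-concave density is bounded by $Ce^{-c|x|}$. It therefore suffices to take $R=C(\rho,q)\,p\log(2+1/Z)$, or to let $R\to\infty$ if $Z=0$. ∎

## 5. Proof of Theorems 1.3 and 1.4

In this section constants may depend on $\rho$, $S$ and $m$, but never on $\mu\in\mathcal P(S)$ or on the sample size.

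### 5.1. The convex discrepancy of empirical measures

Bronshtein's theorem [2] states that a uniformly bounded and uniformly Lipschitz family of convex functions on $[0,1]^m$ can be covered by $\exp(C\varepsilon^{-m/2})$ balls of radius $\varepsilon$ in the uniform norm. If $\chi\in\mathcal F$ and $F:[0,1]^m\to\mathbb R^d$ is $C^2$, then $\chi\circ F+C_F|\cdot|^2$ is convex and Lipschitz, with constants depending only on $F$. One sees this by writing $\chi$ as a supremum of affine functions with slopes in $B$.

Put $\varepsilon_j=2^{2-j}$. It follows that, for some constant $A$, the class
$$\mathcal D_S=\{h\in\mathcal D:\|h\|_S\le4\}$$
has an $\varepsilon_j$-net for $\|\cdot\|_S$ with at most $\exp(A2^{jm/2})$ elements, for each $j\ge0$.

**Lemma 5.1.** *Let $\sigma$ be the empirical measure of $n$ independent samples from $\mu\in\mathcal P(S)$. Let $\sigma'$ be either $\mu$ or the empirical measure of at least $n$ such samples. There is a random variable $\Xi\ge1$, with $\mathbb P(\Xi>\tau)\le Ce^{-\tau}$, such that for all $p\ge2$ and $h\in\mathcal D_S$,*
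$$\Big|\int h\,d(\sigma-\sigma')\Big|\le C\,\Xi\,\big((\sigma+\sigma')\{h\ne0\}\big)^{1-1/p}\sum_{j\ge1:\ \varepsilon_j<\|h\|_S}2^{-j}\min\Big\{1,\frac{2^{jm/2}}n\Big\}^{1/p}.\tag{5.1}$$
*The constant $C$ does not depend on $p$.*

*Proof.* First fix $H>0$ and a Borel function $a$ on $S$ with $|a|\le1$. Let $E=\{a\ne0\}$. By Bernstein's inequality, with probability at least $1-4e^{-H}$,
$$\Big|\int a\,d(\sigma-\mu)\Big|+|\sigma(E)-\mu(E)|\le C\Big(\sqrt{\frac{\mu(E)H}n}+\frac Hn\Big).$$
On this event $\mu(E)\le2\sigma(E)+CH/n$, so we may replace $\mu(E)$ by $\sigma(E)$ on the right. The same applies to $\sigma'$. With $\alpha=(\sigma+\sigma')(E)\le2$, we obtain with probability at least $1-8e^{-H}$ that
$$\Big|\int a\,d(\sigma-\sigma')\Big|\le\min\Big\{\alpha,\ C\Big(\sqrt{\frac{\alpha H}n}+\frac Hn\Big)\Big\}\le C\alpha^{1-1/p}\min\Big\{1,\frac Hn\Big\}^{1/p}.\tag{5.2}$$
The last inequality holds for all $p\ge2$, as one checks by distinguishing $H/n\ge\alpha$ from $H/n<\alpha$.

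Given $h\in\mathcal D_S$, let $\pi_jh$ be a closest element of the $j$-th net, and set $h_j=\Phi_{2\varepsilon_j}(\pi_jh)$. On $S$ we have $|h-h_j|\le3\varepsilon_j$, and $h_j$ vanishes wherever $|h|\le\varepsilon_j$. In particular $h_0=0$, and
$$h=\sum_{j\ge1:\ \varepsilon_j<\|h\|_S}(h_j-h_{j-1})\quad\text{uniformly on }S.$$
The $j$-th increment is bounded by $9\varepsilon_j$ and vanishes on $\{h=0\}$. As $h$ varies, it ranges over at most $\exp(2A2^{jm/2})$ functions.

For an integer $\tau\ge1$, apply (5.2) to all these increments, divided by $9\varepsilon_j$, with $H=(2A+\tau)2^{jm/2}$. The probability that any of the inequalities fails is at most
$$8\sum_{j\ge1}\exp(-\tau2^{jm/2})\le Ce^{-\tau}.$$
Let $\Xi$ be the least $\tau$ for which none fails. Summing over $j$ gives (5.1). ∎

*Proof of Theorem 1.3.* Take $\sigma=\hat\mu_n$ and $\sigma'=\mu$, and split the sum in (5.1) where $2^j=n^{2/m}$.

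If $m\ge5$, choose $p=9/4$. Then $m/(2p)>1$, and both parts of the sum are $O(n^{-2/m})$. Hence $Z_p(\hat\mu_n,\mu)\le C\,\Xi\,n^{-2/m}$, and Theorem 1.1 with $q=2$ gives the result.

If $m\le4$, we may assume $n\ge e^4$. Choose $1/p=1/2-1/\log n$, so that $2<p\le4$. The first part of the sum has $O(\log n)$ terms, each at most $n^{-1/p}=e\,n^{-1/2}$. The second part is $O(n^{-1/2})$. Theorem 1.1 contributes a further factor $\log^2n$, which gives (1.5).

For a source with unbounded support, use Corollary 1.2 and the inequality $Z\log(2+1/Z)\le C(Z+1/n)\log n$. The lower bound is proved in Appendix A.2. ∎

### 5.2. The central limit theorem

We now work under the assumptions of Theorem 1.4, after rescaling so that $K\subset B$. For a random element $F$ of $L^2(\rho)$, write
$$[F]=\big(\mathbb E\|F\|_{L^2(\rho)}^2\big)^{1/2}.$$
Let $F_n=n(\phi_{\hat\mu_n}-\phi_\mu)$, viewed as a symmetric function of $n$ observations. It is continuous in them by (1.1).

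**Lemma 5.2.** *There is $\eta=\eta(d)>0$ such that, whenever $n=a+b$ with $a/n\in[\frac13,\frac23]$,*
$$\big[F_n(Y_1,\dots,Y_n)-F_a(Y_1,\dots,Y_a)-F_b(Y_{a+1},\dots,Y_n)\big]\le Cn^{1/2-\eta}.\tag{5.3}$$

*Proof.* Set $\theta=\frac1{4(d+2)}$, $q=2$ and $p=2+\theta$. Apply Section 3 to the empirical measures $\mu_0,\mu_1$ of the two blocks, with $t=b/n$, so that their mixture is $\hat\mu_n$.

Both blocks have size at least $n/3$. With $m=3$, the $j$-th term of the sum in (5.1) is therefore at most $C2^{-j/4}n^{-1/p}$. The functions $u_i$ are centered and $2$-Lipschitz on $K$, so $M\le4$. Lemma 5.1 gives
$$Z\le C\,\Xi\,n^{-1/p},\qquad Z_*\le C\,\Xi\,n^{-1/p}M^{1/4}.$$

One of the functions $|u_i|$ is at least $M/2$ on the intersection of $K$ with a ball of radius $M/4$ centered in $K$. This set has $\rho$-measure at least $cM^d$, since $K$ is convex and the density is bounded below. By (3.4), it follows that $M\le CZ^{2/(d+2)}$. Now (3.5) yields
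$$\|(1-t)\phi_{\mu_0}+t\phi_{\mu_1}-\phi_{\hat\mu_n}\|_{L^2(\rho)}\le C(Z_*Z)^{1/2}\le C(\Xi\,n^{-1/p})^{1+\theta}.$$
Multiplying by $n$ and taking second moments gives (5.3), with $\eta=\frac{1+\theta}{2+\theta}-\frac12>0$. ∎

*Proof of Theorem 1.4.* We use the Hoeffding decomposition [23, Section 11.4], applied to each coordinate in an orthonormal basis of $L^2(\rho)$. It writes a square-integrable function of $Y_1,\dots,Y_n$ as an orthogonal sum of components indexed by the subsets of $\{1,\dots,n\}$. The decomposition is linear, and a function of the variables in one block only has components indexed by subsets of that block. By symmetry,
$$F_n=e_n+\sum_{i=1}^nI_{\mu,n}(Y_i)+Q_n,$$
where $e_n=\mathbb EF_n$, the function $I_{\mu,n}$ is centered, and $Q_n$ collects the components of order at least two. We project (5.3) onto each of these three parts.

*Order zero.* Using two blocks of size $n$, we get
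$$\Big\|\frac{e_{2n}}{2n}-\frac{e_n}n\Big\|_{L^2(\rho)}\le Cn^{-1/2-\eta}.$$
By Theorem 1.3, $e_n/n\to0$. Summing along $n,2n,4n,\dots$ gives $\|e_n\|_{L^2(\rho)}\le Cn^{1/2-\eta}$.

*Order one.* The singletons of the first block give
$$a\,[I_{\mu,n}(Y_1)-I_{\mu,a}(Y_1)]^2\le Cn^{1-2\eta}\qquad\text{when }a/n\in[\tfrac13,\tfrac23].$$
If $n\le n'\le2n$, this compares both $I_{\mu,n}$ and $I_{\mu,n'}$ with $I_{\mu,3n}$. They are thus within $Cn^{-\eta}$ of each other. Hence $I_{\mu,n}$ converges in $L^2(\mu;L^2(\rho))$ to a centered limit $I_\mu$, and
$$[I_{\mu,n}(Y_1)-I_\mu(Y_1)]\le Cn^{-\eta}.\tag{5.4}$$
Since $F_1$ is bounded, the case $n=1$ gives $[I_\mu(Y_1)]\le C$.

*Higher orders.* Let $n\ge2$ and $a=\lfloor n/2\rfloor$. A component indexed by a set meeting both blocks occurs only in the first term of (5.3). For $\ell\ge2$, the proportion of $\ell$-element sets contained in one block is at most
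$$(a/n)^\ell+(b/n)^\ell\le5/9 .$$
All components of $F_n$ of a given order have the same norm. Therefore $\frac49[Q_n]^2\le Cn^{1-2\eta}$.

Adding the three estimates proves (1.7). The central limit theorem in Hilbert space then gives the convergence in law.

Finally, let $\mu^{(n)}\to\mu$, and choose $Y^{(n)}\sim\mu^{(n)}$ converging almost surely to $Y\sim\mu$. For fixed $\ell$, the function
$$I_{\mu,\ell}(y)=\mathbb EF_\ell(y,Y_2,\dots,Y_\ell)-\mathbb EF_\ell$$
is bounded and jointly continuous in $(\mu,y)$, by (1.1). Since (5.4) is uniform in $\mu$, it follows that
$$[I_{\mu^{(n)}}(Y^{(n)})-I_\mu(Y)]\to0 .$$
Take $n$ independent copies of the pair $(Y^{(n)},Y)$. The two corresponding sums, divided by $\sqrt n$, are at exactly this distance from each other. Applying (1.7) to $\mu^{(n)}$ proves the last assertion. ∎

## Appendix A. Omitted Proofs

### A.1. Proof of Proposition 3.1

Choose smooth convex bodies $K_j\subset\operatorname{int}K$ converging to $K$ in the Hausdorff distance. By mollification, choose smooth convex functions $V_j$ on $K_j$ with $|V_j-V|\le1/j$. The probability measures $\rho_j$ proportional to $e^{-V_j}\mathbf 1_{K_j}$ converge to $\rho$ in total variation.

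Let $\phi_j$ be the sum of $|x|^2/j$ and a mollification of $\phi_\mu$ at scale $1/j$. Let $T_j=\nabla\phi_j$, and let $\psi_j$ be the conjugate of $\phi_j$ over $K_j$. Then $\phi_j\to\phi_\mu$ and $\psi_j\to\psi$ locally uniformly, and the sets $T_j(K_j)$ are uniformly bounded.

Set $f_j=f-\int f\,d\rho_j$. For large $j$ we have $\int|f_j|^r\,d\rho_j\le6/5$. Let $U_j$ solve (4.1) for these data, normalized to have median zero under $\rho_j$. Take $X_j\sim\rho_j$, and put $\tilde Y_j=T_j(X_j)$ and $G_j=g_{U_j}(X_j)$. Integration by parts gives
$$\mathbb E\langle G_j,\nabla u(X_j)\rangle=-\int f_ju\,d\rho_j\qquad\text{for smooth }u.\tag{A.1}$$
For each $k\ge4$, Lemma 4.3 provides $\chi_{j,k}\in\mathcal F$ such that, with probability at least $1-6\cdot2^{-rk}$,
$$U_j(X_j)=2^k(\chi_{j,k}-\psi_j)(\tilde Y_j),\qquad X_j+2^{-k}G_j\in\partial\chi_{j,k}(\tilde Y_j).\tag{A.2}$$

This probability exceeds $\frac12$. By the choice of median, $\chi_{j,k}-\psi_j$ takes both a nonnegative and a nonpositive value on $T_j(K_j)$. For each $k$, the $1$-Lipschitz functions $\chi_{j,k}$ are therefore locally bounded uniformly in $j$. Moreover, (A.2) implies $|G_j|\le2^{k+1}$. Since $r>1$, the vectors $G_j$ are uniformly integrable.

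After a diagonal extraction, $\chi_{j,k}\to\chi_k\in\mathcal F$ locally uniformly for every $k$, and $(X_j,\tilde Y_j,G_j)$ converges in law to some $(X,\tilde Y,G)$. By Skorokhod's theorem, we may assume that the latter convergence is almost sure. Then $X\sim\rho$, $\mathbb E|G|<\infty$, and $\tilde Y\in\partial\phi_\mu(X)$. In particular, $\tilde Y=T(X)$ almost surely.

Uniform integrability lets us pass to the limit in (A.1), which proves (a) for smooth $u$. It extends to Lipschitz $u$ by mollification and dominated convergence, because $X$ has a density.

If the inclusion in (A.2) holds for infinitely many $j$, then $X+2^{-k}G\in\partial\chi_k(\tilde Y)$. Fatou's lemma gives (c). Likewise, if the equality in (A.2) holds simultaneously at levels $k$ and $k+1$ for infinitely many $j$, then $v_k(\tilde Y)=v_{k+1}(\tilde Y)$. This gives (b). ∎

### A.2. Proof of the lower bound (1.6)

We use Assouad's method, with perturbations of the kind used in [14]. Fix a closed cube in the interior of $K$. The density of $\rho$ is bounded above and below on it. Divide it into cubes $P_j$ with centers $x_j$ and side $\ell\asymp n^{-1/d}$, such that $\rho(P_j)\le1/(2n)$.

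Let $\zeta\ne0$ be smooth and compactly supported in $(-\frac12,\frac12)^d$. For a binary vector $\omega$, set
$$\phi_\omega(x)=\tfrac12\sqrt{1+|x|^2}+c_0\ell^2\sum_j\omega_j\,\zeta\Big(\frac{x-x_j}\ell\Big),\qquad\mu_\omega=(\nabla\phi_\omega)_\#\rho .$$
For a small fixed $c_0$, these functions are convex and $1$-Lipschitz. Thus $\mu_\omega\in\mathcal P(B)$ has potential $\phi_\omega$, up to a constant.

Define the seminorms $|u|_j^2=\min_{c}\int_{P_j}|u-c|^2\,d\rho$, so that $\|u\|_{L^2(\rho)}^2\ge\sum_j|u|_j^2$. Suppose that $\omega$ and $\omega'$ differ only at $j$. Then $|\phi_\omega-\phi_{\omega'}|_j^2\ge c\ell^{d+4}$. The two maps agree outside $P_j$, so the laws of the two samples are at total variation distance at most $n\rho(P_j)\le\frac12$. Hence
$$\mathbb E_\omega|\hat\phi-\phi_\omega|_j^2+\mathbb E_{\omega'}|\hat\phi-\phi_{\omega'}|_j^2\ge\tfrac c4\,\ell^{d+4}.$$
Averaging over $\omega$ and summing over $j$, we find that the worst-case squared risk is at least $c\ell^4\asymp n^{-4/d}$.

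For the other term, let $s$ be the median of $x_1$ under $\rho$, and put $s'=s+c_0n^{-1/2}$. The potentials $(x_1-s)_+$ and $(x_1-s')_+$ are at distance at least $cn^{-1/2}$ modulo constants. Their targets are Bernoulli laws on $\{0,e_1\}$, with parameters $\frac12$ and $\frac12+O(c_0n^{-1/2})$. For small $c_0$, the laws of the samples are at total variation distance at most $\frac12$. The same two-point inequality gives a squared risk of at least $c/n$. ∎

### A.3. Proof of the inequality (1.4)

Let $\chi\in\mathcal F$ and $u=\phi_\mu-\phi_\nu$. By mollification, we may assume that $\chi$, $\phi_\mu$ and $\phi_\nu$ are smooth. The vector field $b=\nabla\chi\circ\nabla\phi_\mu$ satisfies $|b|\le1$. Its divergence is the trace of a product of two positive semidefinite matrices, hence is nonnegative. The divergence theorem gives $\int_K|\operatorname{div}b|\,dx\le|\partial K|$. By convexity and integration by parts,
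$$\int_K\big[\chi(\nabla\phi_\mu)-\chi(\nabla\phi_\nu)\big]\,dx\le\int_K\langle b,\nabla u\rangle\,dx\le2|\partial K|\,\|u\|_K .$$
Exchanging $\mu$ and $\nu$, and applying the result to both terms of $h=\chi-\chi'$, proves (1.4). ∎
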